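\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\F{\mathcal F}
\def\E{\mathcal E}
\def\LJ{{\bf LJ}}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\p{\mathfrak p}
\def\bb{\mathbf b}
\def\cc{\mathbf c}
\def\Res{\operatorname{Res}}
\def\Ind{\operatorname{Ind}}
\def\Hom{\operatorname{Hom}}
\def\pf{\noindent{\bf Proof.} }

\begin{document}

\title{A Jacquet-Langlands functor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We lift to a functor the Jacquet-Langlands
transfer from the Grothendieck group of $GL_n$ over a non-archimedean
local field to that of an inner form. The functor takes values in
$\Z/2$-graded representations and commutes with parabolic induction,
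and its Euler characteristic is the transfer. It is built from matrix
factorizations of an element of the completed Bernstein centre. It
sends an irreducible representation to a semisimple one, with no
cancellation between the two degrees. We deduce the sign of every
coefficient of the transfer, and we show that if $\pi\times\pi$ is
irreducible then the transfer of $\pi$ is zero or irreducible up to
sign.

\tableofcontents

\section{Introduction}

The purpose of this article is to carry the Jacquet-Langlands transfer
from Grothendieck groups to categories. Let $F$ be a non-archimedean
local field of any characteristic, and let $D$ be a central division
algebra of dimension $d^2$ over $F$. Representations are smooth,
complex and of finite length. We write $\times$ for normalized
parabolic induction and $\nu$ for the absolute value of the determinant
or reduced norm. The classical correspondence $\bf C$ matches the
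essentially square integrable representations of $GL_{rd}(F)$ with
those of $GL_r(D)$ ([DKV]; see [Ba] for positive characteristic).

Badulescu [Ba] extended it to all representations. The Grothendieck
groups of the $GL_n(F)$ form a ring $\mathcal R(F)$, which is
polynomial in the essentially square integrable representations
$\delta$, and the same holds over $D$. So there is a unique ring
homomorphism
$$\LJ:\mathcal R(F)\to\mathcal R(D)$$
sending a representation $\delta$ of $GL_n(F)$ to ${\bf C}(\delta)$ if
$d$ divides $n$, and to $0$ otherwise. He showed that $\LJ$ satisfies
the character identity, and that it is compatible with Jacquet modules.

This map does not come from an exact functor. Take the simplest case,
$d=2$, and let $\rho$ be a character of $F^*$. The transfer of
$\rho\times\nu\rho$ is zero, while its two constituents have transfers
$\rho'$ and $-\rho'$ for a character $\rho'$ of $D^*$. One is led to
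ask:

1) is $\LJ$ the Euler characteristic of a functor which commutes with
parabolic induction?

2) if so, do the terms of this Euler characteristic cancel when the
functor is applied to an irreducible representation?

The functors studied so far in connection with $\LJ$ come from
geometry. The cohomology of the Lubin-Tate and Drinfeld towers concerns
the group $D^*$ alone, and it gives the correspondence tensored with a
Galois representation; see [Da1] for the elliptic representations. Dat
discusses in [Da2] a possible cohomological realization of the
transfer, and its link with the signs of the coefficients. For general
inner forms, [HKW] computes the Euler characteristic of the cohomology
of local shtuka spaces on the elliptic elements, where induced
representations are invisible. As far as we know, question 1) was open
for every $D\neq F$.

We answer both questions. Let $\mathcal C(F)$ be the category of
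representations of the groups $GL_n(F)$ on which the Bernstein centre
acts semisimply. It contains the irreducible representations and is
stable under subquotients and under $\times$. Its Grothendieck ring is
therefore $\mathcal R(F)$. For an irreducible representation $\pi$ over
$F$ or over $D$, let $o(\pi)$ be the dimension of the graded nilpotent
orbit attached to its Langlands parameter (section \ref{refine}).

\medskip
\noindent{\bf Theorem.} {\it There is a functor $\F=\F^0\oplus\F^1$
from $\mathcal C(F)$ to the $\Z/2$-graded representations of the groups
$GL_r(D)$ with the following properties.

a) A short exact sequence gives a natural six-term exact sequence.

b) There is a natural isomorphism
$\F(\pi_1\times\pi_2)\simeq\F\pi_1\times\F\pi_2$ of $\Z/2$-graded
representations.

c) We have $[\F^0\pi]-[\F^1\pi]=\LJ(\pi)$.

d) If $\pi$ is irreducible, then $\F\pi$ is semisimple. An irreducible
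representation $\pi'$ can occur in it only in degree $o(\pi)-o(\pi')$
modulo $2$.}
\medskip

See th.~\ref{functor} and th.~\ref{pure} for precise statements. The
two unusual features of the theorem are forced: no such functor exists
with a bounded $\Z$-grading, and none exists on the category of all
representations of finite length (comments 1 and 2 to
th.~\ref{functor}). Our construction is algebraic and depends on some
choices. We do not relate it to the cohomology of the towers.

The method is the argument of [Ba], th.~3.6, carried out on modules.
There one writes the geometric lemma on both groups. The terms which cut
a block of size $d$ die in the quotient of $\mathcal R(F)$ by the kernel
of $\LJ$, and the remaining terms are exactly those of the inner form.
Here we replace this quotient by a category of modules with a
differential whose square is a well-chosen central element $W$. The
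unwanted terms of the geometric lemma then become contractible. In
section 2 we use this to recover the Hecke algebras of $GL_r(D)$ from
those of $GL_{rd}(F)$. In section 3 we define the functor and prove the
theorem.

We use several other known ideas. Matrix factorizations are due to
Eisenbud [Ei], and lemma \ref{one} is a form of Kn\"orrer periodicity
[Kn]. The closest precedent for th.~\ref{endo} is the work of McNamara
and Tingley [MT], who obtain the quiver Hecke algebra of a root
subsystem from the endomorphisms of products of root modules. The
element $W$ is what makes our functor commute with all inductions. The
statement of the theorem is modelled on the Duflo-Serganova functor for
Lie superalgebras ([DS], [HW]).

Section 4 gives applications. Following [LM1], call $\pi$
{\it $\square$-irreducible} if $\pi\times\pi$ is irreducible. We show
that $\F\pi$ is then zero or irreducible, by adapting an argument of
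[KKKO]. That $\LJ(\pi)$ is zero or irreducible up to sign was known for
unitary representations ([Ta2], [Ba2]) and for ladder representations
([BLM]). These are $\square$-irreducible, as are many others ([LM1],
[LM2]).

\section{The Hecke algebra of the inner form as an algebra of
endomorphisms}

\subsection{Quiver Hecke algebras}

Consider a quiver which is a disjoint union of lines
$\cdots\to\bullet\to\bullet\to\cdots$. For vertices $i,j$ put
$(i,j)=2$ if $i=j$, $(i,j)=-1$ if $i$ and $j$ are adjacent, and
$(i,j)=0$ otherwise. Put $Q_{ij}(u,v)=0$ if $i=j$, $u-v$ if $i\to j$,
$v-u$ if $j\to i$, and $1$ otherwise.

Let $\alpha$ be a sum of $h$ vertices. The $\C$-algebra $R(\alpha)$ of
[KL] and [Ro] is generated by orthogonal idempotents $e(w)$ of sum $1$,
indexed by the words $w$ of weight $\alpha$, and by
$x_1,\dots,x_h,\tau_1,\dots,\tau_{h-1}$. The $x_k$ commute with each
other and with the $e(w)$. We have $\tau_ke(w)=e(s_kw)\tau_k$, and
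$\tau_k\tau_l=\tau_l\tau_k$ if $|k-l|>1$. Finally, writing
$Q=Q_{w_kw_{k+1}}$,
\begin{gather}
\tau_k^2e(w)=Q(x_k,x_{k+1})e(w),\label{quad}\\
(\tau_kx_l-x_{s_k(l)}\tau_k)e(w)=
\delta_{w_k,w_{k+1}}(\delta_{l,k+1}-\delta_{l,k})e(w),\label{dot}\\
(\tau_{k+1}\tau_k\tau_{k+1}-\tau_k\tau_{k+1}\tau_k)e(w)=
\delta_{w_k,w_{k+2}}
\frac{Q(x_k,x_{k+1})-Q(x_{k+2},x_{k+1})}{x_k-x_{k+2}}e(w).
\label{cubic}
\end{gather}
The algebra is graded by $\deg x_k=2$ and
$\deg\tau_ke(w)=-(w_k,w_{k+1})$. We write $qX$ for the graded module
$X$ with its degrees raised by $1$. Concatenation of words gives an
exact induction functor $\Ind$ from modules over
$R(\alpha_1)\otimes\dots\otimes R(\alpha_p)$, with exact right adjoint
$\Res_{\alpha_1,\dots,\alpha_p}$. Both preserve finitely generated
projective modules. Put $X\circ Y=\Ind(X\boxtimes Y)$. We use four known
facts.

\smallskip
{\bf (A)} ([KL], th.~2.5.) The space $e(w)R(\alpha)e(w')$ is free over
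$\C[x_1,\dots,x_h]$. It has a basis of products of the $\tau_k$, indexed
by the permutations taking $w'$ to $w$. The degree of a basis element is
$-\sum(i,j)$, summed over the pairs of letters which cross.

\smallskip
{\bf (B)} (Geometric lemma: [KL], prop.~2.18; [BKM], th.~2.1.) Let $X_j$
be an $R(\gamma_j)$-module for $1\le j\le m$. Then
$\Res_{\alpha_1,\dots,\alpha_p}(X_1\circ\dots\circ X_m)$ has a finite
filtration, functorial in the $X_j$. Its subquotients are indexed by the
matrices $(\gamma_{jk})$ with $\sum_k\gamma_{jk}=\gamma_j$ and
$\sum_j\gamma_{jk}=\alpha_k$. Such a subquotient is induced from
$\boxtimes_j\Res_{\gamma_{j1},\dots,\gamma_{jp}}X_j$, with degrees
shifted by $-\sum_{j<j',\,k>k'}(\gamma_{jk},\gamma_{j'k'})$. If
$(\alpha_k)=(\gamma_j)$, the first step of the filtration is
$X_1\boxtimes\dots\boxtimes X_m$.

\smallskip
{\bf (C)} (Second adjunction: [LV], th.~2.2.) Up to a shift of degrees,
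induction from $R(\alpha_1)\otimes R(\alpha_2)$ has as left adjoint
$\Res_{\alpha_2,\alpha_1}$ followed by the exchange of the two factors.
This expresses an isomorphism of bimodules, so it applies to all
modules.

\smallskip
{\bf (D)} (Intertwiners: [KKK], \S1.3.) Put $\varphi_ke(w)=\tau_ke(w)$
if $w_k\ne w_{k+1}$, and
$\varphi_ke(w)=((x_{k+1}-x_k)\tau_k-1)e(w)$ otherwise. The $\varphi_k$
satisfy the braid relations. They define homomorphisms
$\Phi_{X,Y}:X\circ Y\to Y\circ X$, functorial in $X$ and $Y$, which also
satisfy the braid relations. The composite $\Phi_{Y,X}\Phi_{X,Y}$ is
induced by the central element which acts on $e(w)X\boxtimes e(w')Y$ as
$$\prod_{w_k\ne w'_l}Q_{w_kw'_l}(x_k\otimes1,1\otimes x_l).$$

\subsection{The two groups}\label{dict}

Let $I$ be the set of classes of irreducible cuspidal representations of
all the $GL_p(F)$, with arrows $\rho\to\nu\rho$. For $\rho$ on
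$GL_p(F)$, put $s=s(\rho)=d/\gcd(d,p)$. This number is constant on each
line of $I$. We view a segment
$\Delta=\{\rho,\nu\rho,\dots,\nu^{k-1}\rho\}$ as an element of $\N I$,
and write $\delta(\Delta)$ for the unique irreducible quotient of
$\rho\times\dots\times\nu^{k-1}\rho$. We say that $\Delta$
{\it transfers} if $s$ divides $k$, that is, if $d$ divides $pk$.

The following is recalled in [Ba], \S\S3.1 and 3.3, from [DKV] and
[Ta1]. The representation ${\bf C}(\delta(\Delta))$ is cuspidal exactly
when $k=s$. So the set $I'$ of cuspidal representations of the groups
$GL_r(D)$ is identified with the set of segments $\beta$ of length $s$.
Its arrows are $\beta\to\nu^s\beta$. A segment $\Delta$ which transfers
is a union of consecutive elements of $I'$, hence is a segment of $I'$.
The essentially square integrable representation $\delta'(\Delta)$
attached to it over $D$ is ${\bf C}(\delta(\Delta))$.

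Write the vertices of a line of $I$ as $\epsilon_i-\epsilon_{i+1}$, with
the $\epsilon_i$ orthonormal. The elements of $I'$ on that line are then
the $\epsilon_i-\epsilon_{i+s}$. They are linearly independent, and the
inclusion $\N I'\subset\N I$ preserves the forms $(\ ,\ )$. From now on
$R(\alpha)$ is the algebra of the quiver $I$ and $R'(\alpha)$ is that of
$I'$. We put $R'(\alpha)=0$ if $\alpha\notin\N I'$. The generators of
$R'(\alpha)$ are written $e(\bb)$, $y_k$, $\tau'_k$.

\smallskip
{\bf (E)} The category of representations over $F$ with cuspidal support
$\alpha$ is equivalent to the category of finite-dimensional
$R(\alpha)$-modules on which the $x_k$ are nilpotent. The equivalences
can be chosen so that $\times$ corresponds to $\circ$, up to a natural
isomorphism. The Bernstein centre acts semisimply if and only if the
centre of $R(\alpha)$ does. The same holds over $D$ with $R'(\alpha)$.

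This combines the description of the blocks by affine Hecke algebras of
type $A$ ([BuK], [SS], [MS]) with the isomorphism between completions of
these algebras and of quiver Hecke algebras ([BK], [Ro]). Under (E),
$\delta(\Delta)$ corresponds to the one-dimensional module $L(\Delta)$
supported on the increasing word of weight $\Delta$. Likewise
$\delta'(\Delta)$ corresponds to a one-dimensional module $L'(\Delta)$.

\subsection{Curved modules}

Number each line of $I$ by $\Z$. Put $t_i=1-s$ if $s$ divides $i$, and
$t_i=1$ otherwise. Extend $t$ additively to $\N I$. Then, for
$\beta\in I'$,
\begin{equation}\label{t}
t(\beta)=0,\qquad t(\gamma)\ne0\ \text{ for every proper non-empty
subset }\gamma\subset\beta.
\end{equation}
Define a central element of degree $2$ in $R(\alpha)$ by
$$W=\sum_w\sum_kt_{w_k}x_ke(w).$$
It restricts to $W\otimes1+1\otimes W$ on
$R(\alpha_1)\otimes R(\alpha_2)$. On any tensor product of the
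$R(\alpha)$ we write $W$ for the sum of these elements.

A {\it curved module} is a $\Z/2$-graded module $X$ with an odd
endomorphism $\partial$ such that $\partial^2=W$. We call the
$\Z/2$-grading the {\it parity}, to distinguish it from the degree. A
{\it factorization} is a curved module which is finitely generated and
projective. A module killed by $W$ is regarded as an even curved module
with $\partial=0$. The operations $\boxtimes$, $\Ind$, $\Res$ and the
maps $\Phi_{X,Y}$ extend to curved modules, with the usual sign rule.

If $X$ and $Y$ are curved, then $\Hom(X,Y)$ is a complex for
$f\mapsto\partial f-(-1)^{|f|}f\partial$, because $W$ is central. We
write $H(X,Y)$ for its cohomology. If $X$ is a factorization, a short
exact sequence in $Y$ gives a six-term exact sequence. A curved module
is {\it contractible} if its identity map is a boundary. This property
is preserved by $\Ind$, and by $\boxtimes$ with any curved module.

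\begin{lemma}\label{contr}
Let $X$ be a factorization over
$R(\gamma_1)\otimes\dots\otimes R(\gamma_p)$. If $t(\gamma_j)\ne0$ for
some $j$, then $X$ is contractible.
\end{lemma}

\pf The relations of $R(\gamma_j)$ are invariant under translating all
the $x_k$ by the same amount. So there is a derivation $a\mapsto a'$ of
the tensor product which sends the $x_k$ of the $j$-th factor to $1$ and
kills all other generators. We have $W'=t(\gamma_j)$. As $X$ is
projective, there is an even $\C$-linear map $\nabla:X\to X$ with
$\nabla(av)=a'v+a\nabla v$. The commutator
$\eta=\nabla\partial-\partial\nabla$ is an odd module homomorphism, and
$$\partial\eta+\eta\partial=\nabla W-W\nabla=t(\gamma_j).\qed$$

We now attach a factorization to each $\beta\in I'$. Call its vertices
$1\to2\to\dots\to s$. No letter is repeated in a word of weight $\beta$.
Hence the right side of (\ref{cubic}) vanishes, and the element
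$\tau_{w,w'}$ of (A) does not depend on a reduced expression. Let
$\xi_j$ be the central element which equals $x_k$ on the words with
$w_k=j$, and put $u_j=\xi_j-\xi_{j+1}$. By (\ref{quad}),
$$\tau_{w,w'}\tau_{w',w''}=\tau_{w,w''}\prod u_j,$$
where $j$ runs over the indices for which the order of $j$ and $j+1$ in
$w'$ differs from their order in both $w$ and $w''$.

For $\varepsilon\in\{0,1\}^{s-1}$, choose a word $w_\varepsilon$ in
which $j+1$ precedes $j$ exactly when $\varepsilon_j=1$. Put
$$K_\beta=\bigoplus_\varepsilon R(\beta)e(w_\varepsilon).$$
The generator $e(w_\varepsilon)$ has degree $0$ and parity
$\sum_j\varepsilon_j$. Let $f_j$ be the endomorphism given on the
summand $\varepsilon$ by right multiplication by
$(-1)^{\varepsilon_1+\dots+\varepsilon_{j-1}}
\tau_{w_\varepsilon,w_{\varepsilon'}}$, where $\varepsilon'$ is
$\varepsilon$ with the $j$-th entry changed. The $f_j$ are odd of degree
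$1$, they anticommute, and $f_j^2=u_j$. By (\ref{t}) we have
$W=\sum_{j<s}c_ju_j$ with $c_j=t_1+\dots+t_j\neq0$. So
$$\partial=\sum_{j<s}\sqrt{c_j}\,f_j$$
makes $K_\beta$ a factorization.

\begin{lemma}\label{one}
The algebra $H(K_\beta,K_\beta)$ is even and equal to $\C[y]$, where $y$
is the common class of the $\xi_j$.
\end{lemma}

\pf By (A) and the product formula above, the complex
$\Hom(K_\beta,K_\beta)$ is the tensor product of $\C[\xi_1]$ and of
$s-1$ complexes $A_j$. Here $A_j$ is free over $\C[u_j]$, with even
basis elements $e_0,e_1$ and odd basis elements $a,b$. Their products
satisfy $a=e_0ae_1$, $b=e_1be_0$, $ab=u_je_0$ and $ba=u_je_1$. Up to the
factor $\sqrt{c_j}$, the differential is the supercommutator with $a+b$:
$$e_0\mapsto b-a,\qquad e_1\mapsto a-b,\qquad
a\mapsto u_j(e_0+e_1),\qquad b\mapsto u_j(e_0+e_1).$$
So the cohomology of $A_j$ is $\C$, spanned by the identity, and $u_j$
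is a boundary.\qed

For a word $\bb=(\beta_1,\dots,\beta_m)$ in $I'$, put
$K_\bb=K_{\beta_1}\circ\dots\circ K_{\beta_m}$. Let $K(\alpha)$ be the
direct sum of the $K_\bb$ of weight $\alpha$. The next lemma plays the
part of the comparison of double cosets in [Ba], th.~3.6.

\begin{lemma}\label{geom}
The factorization $\Res_{\alpha_1,\dots,\alpha_p}K_\cc$ has a finite
filtration whose subquotients are factorizations of two kinds:

- contractible ones;

- one copy of $K_{\cc_1}\boxtimes\dots\boxtimes K_{\cc_p}$ for each way
of dividing $\cc$ into subwords $\cc_k$ of weights $\alpha_k$. Its
parity is not shifted. Its degrees are shifted by $-\sum(\beta,\beta')$,
summed over the pairs of letters of $\cc$ which cross.
\end{lemma}

\pf Apply (B). The filtration is functorial, so it is stable under
$\partial$. Suppose that the matrix $(\gamma_{jk})$ cuts the $j$-th
letter $\beta$ of $\cc$ into at least two non-zero parts. By (\ref{t})
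and lemma \ref{contr}, $\Res_{\gamma_{j1},\dots,\gamma_{jp}}K_\beta$ is
contractible, and hence so is the subquotient. The other matrices give
the terms of the second kind.\qed

\subsection{The endomorphism algebra}

Put $\E(\alpha)=H(K(\alpha),K(\alpha))^{\rm op}$. Induction gives maps
$\E(\alpha_1)\otimes\E(\alpha_2)\to\E(\alpha_1+\alpha_2)$. Let $e(\bb)$
be the projection on $K_\bb$. Let $y_k$ act on $K_\bb$ by the element
$y$ of the $k$-th factor.

\begin{theo}\label{endo}
The algebra $\E(\alpha)$ is even. There are isomorphisms of graded
algebras $R'(\alpha)\simeq\E(\alpha)$ which match the elements $e(\bb)$
and $y_k$ of the two sides and are compatible with induction.
\end{theo}

\pf We proceed in three steps.

\smallskip
{\it Step 1: the size of $\E(\alpha)$.} Let
$\bb=(\beta_1,\dots,\beta_m)$. By adjunction,
$$e(\bb)\E(\alpha)e(\cc)=H(K_{\beta_1}\boxtimes\dots\boxtimes
K_{\beta_m},\ \Res_{\beta_1,\dots,\beta_m}K_\cc).$$
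Apply lemma \ref{geom}. The elements of $I'$ are linearly independent,
so the terms of the second kind are indexed by the permutations taking
$\cc$ to $\bb$. By lemma \ref{one}, each contributes an even free module
of rank one over $\C[y_1,\dots,y_m]$. The connecting maps are odd, so
they vanish. Thus $\E(\alpha)$ is even and free over
$\C[y_1,\dots,y_m]$. Comparing the shifts with (A), we see that it has
the same graded dimension as $R'(\alpha)$.

\smallskip
{\it Step 2: words of two letters.} Let $\alpha=\beta+\beta'$. Let
$\iota\in\E(\alpha)$ be given on $K_\beta\circ K_{\beta'}$ by
$\Phi_{K_\beta,K_{\beta'}}$, and similarly for the other order. By (D)
and lemma \ref{one},
\begin{equation}\label{iota}
\iota y_1=y_2\iota,\qquad \iota y_2=y_1\iota,\qquad
\iota^2=\pm(y_1-y_2)^N
\end{equation}
on each idempotent, where $N$ is the number of adjacent pairs in
$\beta\times\beta'$. In particular $\iota^2\ne0$. We construct $\tau'$
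satisfying (\ref{quad}) and (\ref{dot}), such that on each idempotent
\begin{equation}\label{prop}
\iota=g(y_1,y_2)\,\varphi'\quad\text{with $g$ a non-zero polynomial.}
\end{equation}
Here $\varphi'$ is formed from $\tau'$ as in (D).

{\it First case: $\beta\ne\beta'$.} By step 1, the two diagonal blocks
of $\E(\alpha)$ equal $\C[y_1,y_2]$. Each of the other two blocks is
free of rank one, on a generator of degree $-(\beta,\beta')$. Let
$\tau'$ be the sum of these generators. Then (\ref{prop}) holds, and
(\ref{iota}) gives $\tau'y_1=y_2\tau'$ and $\tau'y_2=y_1\tau'$. Again by
(\ref{iota}), $\tau'^2e(\beta,\beta')$ is a polynomial which divides
$(y_1-y_2)^N$. In view of its degree, it is a non-zero multiple of
$(y_1-y_2)^{-(\beta,\beta')}$. Rescaling one generator gives
(\ref{quad}) on $e(\beta,\beta')$. The relation on $e(\beta',\beta)$
follows, by computing $\tau'^3$ in two ways.

{\it Second case: $\beta=\beta'$.} By step 1 and the last assertion of
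(B), $\E(\alpha)$ has a basis $1,\tau'$ over $\C[y_1,y_2]$ with
$\deg\tau'=-2$. There is nothing in degree $-4$, so $\tau'^2=0$. Write
$\iota=g_0+g_1\tau'$. We have $g_1\neq0$, since $\iota$ does not commute
with $y_1$. From (\ref{iota}),
$$g_1(\tau'y_2-y_1\tau')=(y_1-y_2)g_0=-g_1(\tau'y_1-y_2\tau').$$
So $\tau'y_2-y_1\tau'$ is a polynomial of degree $0$, that is, a scalar
$c$, and $\tau'y_1-y_2\tau'=-c$. If $c=0$, then $g_0=0$ and
$\iota^2=0$, which is false. We may therefore rescale $\tau'$ so that
$c=1$. This gives (\ref{dot}). It also gives $g_1=(y_1-y_2)g_0$, that
is, $\iota=-g_0\varphi'$.

\smallskip
{\it Step 3: the general case.} Define $\tau'_k$, $\varphi'_k$ and
$\iota_k$ by applying step 2 to the factors $k$ and $k+1$. All the
defining relations of $R'(\alpha)$ then hold, except perhaps
(\ref{cubic}).

The $\iota_k$ satisfy the braid relations, by (D). Substitute
(\ref{prop}) in them. The same product of three polynomials $g$ appears
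on both sides, and $\E(\alpha)$ is torsion-free over the polynomials. So
the $\varphi'_k$ satisfy the braid relations.

Expand
$\varphi'_{k+1}\varphi'_k\varphi'_{k+1}-\varphi'_k\varphi'_{k+1}
\varphi'_k$ on an idempotent, using only the relations already proved.
We obtain a product of factors $y_a-y_b$ times the difference of the two
sides of (\ref{cubic}), plus a polynomial combination of words of length
at most two in the $\tau'$. The same computation is valid in
$R'(\alpha)$. There (A) and (D) show that the coefficients of this
combination are zero. Hence (\ref{cubic}) holds in $\E(\alpha)$.

We now have a graded homomorphism $R'(\alpha)\to\E(\alpha)$, compatible
with induction. For a permutation $\sigma$, the element
$\varphi'_\sigma e(\bb)$ is not zero in $\E(\alpha)$, because
$\varphi'_{\sigma^{-1}}\varphi'_\sigma e(\bb)$ is a non-zero polynomial.
Also $\varphi'_\sigma y_k=y_{\sigma(k)}\varphi'_\sigma$. So these
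elements are linearly independent over the polynomials. In $R'(\alpha)$,
every element has a non-zero polynomial multiple in their span. Thus the
homomorphism is injective. By step 1 it is bijective.\qed

\section{The functor}

\subsection{Definition and compatibility with induction}

For any $R(\alpha)$-module $M$ killed by $W$, put
$$\F M=H(K(\alpha),M).$$
By th.~\ref{endo}, this is a $\Z/2$-graded $R'(\alpha)$-module. If $M$
is graded, so is $\F M$. If $M$ is finite-dimensional with nilpotent
$x_k$, then $\F M$ is finite-dimensional with nilpotent $y_k$.

A representation in $\mathcal C(F)$ gives a module on which $W$ is both
semisimple and nilpotent, hence zero. Through (E), $\F$ therefore
defines a functor on $\mathcal C(F)$.

\begin{theo}\label{functor}
a) An exact sequence $0\to M_1\to M_2\to M_3\to0$ of modules killed by
$W$ gives a natural exact sequence
$$\F^0M_1\to\F^0M_2\to\F^0M_3\to\F^1M_1\to\F^1M_2\to\F^1M_3\to\F^0M_1.$$
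For graded modules, the two connecting maps raise degrees by $1$.

b) If $M_1$ and $M_2$ are killed by $W$, then induction of morphisms
gives a natural isomorphism
$$\F M_1\circ\F M_2\simeq\F(M_1\circ M_2).$$
It preserves parity and degree, and it is associative.

c) If $\Delta$ transfers, then $\F L(\Delta)=L'(\Delta)$, in parity $0$
and degree $0$. Otherwise $\F L(\Delta)=0$. For every $\pi$ in
$\mathcal C(F)$ we have $[\F^0\pi]-[\F^1\pi]=\LJ(\pi)$.
\end{theo}

\pf a) The module $K(\alpha)$ is projective, and its differential has
degree $1$.

b) Let $M_i$ have weight $\alpha_i$. Put $\alpha=\alpha_1+\alpha_2$ and
${\bf K}=K(\alpha_1)\boxtimes K(\alpha_2)$. By (C), there is a
factorization $X$ over $R(\alpha_1)\otimes R(\alpha_2)$ such that
\begin{equation}\label{adj}
H(K(\alpha),\Ind Y)=H(X,Y)
\end{equation}
functorially in the curved module $Y$. It is
$\Res_{\alpha_2,\alpha_1}K(\alpha)$ with the two factors exchanged.

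By lemma \ref{geom}, $X$ has a filtration whose subquotients are
contractible or of the form $K_{\bb_1}\boxtimes K_{\bb_2}$. They are
projective, so each step splits as a sequence of modules. The
obstruction to splitting it as a sequence of curved modules is an odd
class in $H(\ ,\ )$. By th.~\ref{endo} and the K\"unneth formula, there
is no non-zero odd class between such subquotients. By induction along
the filtration, $X$ is their direct sum. Consequently composition
$$H(X,{\bf K})\otimes_{R'(\alpha_1)\otimes R'(\alpha_2)}H({\bf K},Y)
\to H(X,Y)$$
is bijective, since it is so when $X$ is replaced by a contractible
factorization or by a summand of $\bf K$.

Take $Y=M_1\boxtimes M_2$. Then $H({\bf K},Y)=\F M_1\boxtimes\F M_2$. By
(\ref{adj}) and th.~\ref{endo},
$H(X,{\bf K})=H(K(\alpha),K(\alpha_1)\circ K(\alpha_2))$ is the bimodule
which defines induction for $R'$. So the left side is
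$\F M_1\circ\F M_2$, and the right side is $\F(M_1\circ M_2)$. The map
sends $a\otimes(f_1\boxtimes f_2)$ to $a\cdot(f_1\circ f_2)$, where
$f_1\circ f_2$ is the induced morphism. The remaining assertions are
clear from this formula.

c) The module $K_\bb$ is a sum of modules $R(\alpha)e(w)$, where $w$ is
a concatenation of words $w_\varepsilon$. Such a $w$ is the increasing
word of $\Delta$ only if $\Delta$ transfers, $\bb$ is its increasing
word in $I'$, and every $\varepsilon$ is zero. So
$\Hom(K(\Delta),L(\Delta))$ is zero, or it is a line in parity $0$ and
degree $0$ supported on that word $\bb$. This proves the first
assertion.

By a) and b), $\pi\mapsto[\F^0\pi]-[\F^1\pi]$ is a ring homomorphism
$\mathcal R(F)\to\mathcal R(D)$. It agrees with $\LJ$ on the generators
$\delta(\Delta)$.\qed

\medskip
\noindent{\bf Comments.} In 1) and 2), take $d=2$ and a character
$\rho$. There are non-split exact sequences
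$$0\to\zeta\to\rho\times\nu\rho\to\delta\to0,\qquad
0\to\delta\to\nu\rho\times\rho\to\zeta\to0,$$
with $\delta$ essentially square integrable and $\zeta$ a character. Let
$T^*$ be a cohomological functor which commutes with induction and lifts
$\LJ$. It kills $\rho$ and $\nu\rho$, hence both middle terms.

\smallskip
1) The connecting maps give
$T^i\delta\simeq T^{i+1}\zeta\simeq T^{i+2}\delta$. As
$\LJ(\delta)\ne0$, the functor cannot have a bounded $\Z$-grading.

\smallskip
2) The algebra $R(\rho+\nu\rho)/(\xi_1)$ is the path algebra of a cycle
of length two. So there is a uniserial representation $U$ with layers
$\delta,\zeta,\delta$. Its radical is $\nu\rho\times\rho$, and its
quotient by the socle is $\rho\times\nu\rho$. If $T^*$ were defined on
$U$, the connecting map $T^i\delta\to T^{i+1}\zeta$ would factor through
$T^{i+1}(\nu\rho\times\rho)=0$. Hence $T^*$ cannot be defined on all
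representations of finite length.

\smallskip
3) The functor also commutes with restriction. For a module $Y$ over
$R(\alpha_1)\otimes R(\alpha_2)$ killed by $W$, put
$\F Y=H({\bf K},Y)$. Adjunction then gives
$\F\Res_{\alpha_1,\alpha_2}M=\Res_{\alpha_1,\alpha_2}\F M$. This lifts
the compatibility of $\LJ$ with Jacquet modules proved in [Ba].

\subsection{The image of an irreducible representation}\label{refine}

Let $\m=\Delta_1+\dots+\Delta_k$ be a multisegment of $I$. It defines a
representation of the quiver $I$, the sum of the indecomposable
representations of dimensions $\Delta_j$. Let $o(\m)$ be the dimension
of its orbit under base change.

Order the $\Delta_j$ so that, on each line, the pairs (beginning, end)
decrease lexicographically. Let $c=\sum_\Delta\binom{m_\Delta}2$, where
$m_\Delta$ is the multiplicity of $\Delta$ in $\m$. Let
$c^*=\sum_{i<j}(\Delta_i,\Delta_j)-c$. Put
$$S(\m)=q^{c}L(\Delta_1)\circ\dots\circ L(\Delta_k),\qquad
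S^*(\m)=q^{c^*}L(\Delta_k)\circ\dots\circ L(\Delta_1).$$
These graded modules are dual to each other, and they are killed by $W$.
We use two more known facts. They follow from the identification of the
$[S(\m)]$ with a dual PBW basis ([KR], [BKM]), the geometric description
of $R(\alpha)$ ([VV]), and Lusztig's description of the canonical basis
by intersection cohomology, which vanishes in odd degrees ([Lu]).

\smallskip
{\bf (F)} The head $L(\m)$ of $S(\m)$ is simple and self-dual. Every
simple graded module is a shift of exactly one $L(\m)$. The other
constituents of $S(\m)$ are of the form $q^jL(\n)$, with $o(\n)>o(\m)$,
$j\ge1$ and $j\equiv o(\n)-o(\m)\pmod 2$.

\smallskip
{\bf (G)} The algebra $R(\alpha)$ is graded Morita equivalent to an
algebra in non-negative degrees with semisimple part of degree $0$, over
which the $L(\m)$ lie in degree $0$. Hence a finite-dimensional graded
module whose constituents are unshifted modules $L(\m)$ is semisimple.

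\smallskip
Under (E), $L(\m)$ is the Langlands quotient attached to $\m$. We say
that $\m$ {\it transfers} if all its segments do. Such multisegments are
the multisegments of $I'$. Facts (F) and (G) hold for the quiver $I'$ as
well, and we write $S'(\m)$, $S'^*(\m)$, $L'(\m)$ for its modules. The
symbol $o(\m)$ always refers to the quiver $I$. We put $o(\pi)=o(\m)$ if
$\pi$ is $L(\m)$ or $L'(\m)$.

The chosen order is also decreasing on each line of $I'$, and $c$ and
$c^*$ are the same for the two quivers. So th.~\ref{functor} gives
\begin{equation}\label{std}
\F S(\m)=S'(\m),\qquad\F S^*(\m)=S'^*(\m)
\end{equation}
in parity $0$ if $\m$ transfers. Both are zero otherwise.

\begin{theo}\label{pure}
The graded module $\F L(\m)$ is a direct sum of unshifted modules
$L'(\p)$. The module $L'(\p)$ can occur only in parity $o(\m)-o(\p)$. If
$\m$ transfers, then $L'(\m)$ occurs.
\end{theo}

\pf Fix the weight of $\m$ and argue by descending induction on $o(\m)$.
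Let $N$ be the kernel of $S(\m)\to L(\m)$. By (F), the induction
hypothesis and th.~\ref{functor} a), every constituent of $\F N$ is some
$q^jL'(\p)$ with $j\ge1$. If $j=1$, it comes from a constituent $qL(\n)$
of $N$. Its parity is then $o(\n)-o(\p)\equiv o(\m)-o(\p)+1$.

Let $q^jL'(\p)$ be a constituent of $\F L(\m)$. Consider the exact
sequence
$$\F N\to\F S(\m)\to\F L(\m)\to\F N,$$
whose last map is odd and raises degrees by $1$. There are two
possibilities.

- The constituent comes from $\F S(\m)$. By (\ref{std}) and (F), we have
$j\ge0$. If $j=0$, then $\p=\m$ and the parity is $0$.

- The module $q^{j+1}L'(\p)$ is a constituent of $\F N$, in the opposite
parity. Again $j\ge0$. If $j=0$, the parity of our constituent is
$o(\m)-o(\p)$.

Now use the dual sequence $0\to L(\m)\to S^*(\m)\to N^*\to0$. It gives
an exact sequence
$$\F N^*\to\F L(\m)\to\F S^*(\m),$$
whose first map raises degrees by $1$. The constituents of $\F N^*$ have
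shifts at most $-1$, and those of $\F S^*(\m)$ have shifts at most $0$.
Hence $j\le0$.

So $j=0$ for every constituent, and the parity is as stated. By (G),
$\F L(\m)$ is semisimple. Finally, if $\m$ transfers, the unshifted
constituent $L'(\m)$ of $\F S(\m)$ does not come from $\F N$. It
therefore survives in $\F L(\m)$.\qed

This completes the proof of the theorem of the introduction. On
Grothendieck groups it gives the following.

\begin{cor}\label{sign}
Let $\pi$ be irreducible. Then
$$\LJ(\pi)=\sum_{\pi'}(-1)^{o(\pi)-o(\pi')}\,[\F\pi:\pi']\,\pi',$$
where $\pi'$ runs over the irreducible representations of the inner
form. In particular $\F\pi=0$ if and only if $\LJ(\pi)=0$.\qed
\end{cor}

\section{Some consequences for irreducibility}

\subsection{$\square$-irreducible representations}

We use two results of [KKKO], \S3, valid for both quivers. Suppose that
$M\circ M$ is simple. Then all powers of $M$ are simple. Moreover
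$M\circ M'$ and $M'\circ M$ have a simple socle for every simple module
$M'$.

\begin{theo}\label{square}
If $\pi$ is $\square$-irreducible, then $\F\pi$ is zero, or it is
irreducible and $\square$-irreducible. In particular $\LJ(\pi)$ is zero
or irreducible up to sign.
\end{theo}

\pf Let $M$ be the simple $R(\alpha)$-module attached to $\pi$, and put
$X=\F M$. We may assume $X\ne0$. Then $\alpha\in\N I'$, so
$t(\alpha)=0$. By th.~\ref{pure} we can write $X=A\oplus B$, with $A$
simple and of a single parity. We must show that $B=0$.

Let $\vartheta:R(\alpha)\to R(\alpha)[z]$ send each $x_k$ to $x_k+z$ and
fix the other generators. Let $M_z$ be $M[z]$, with $R(\alpha)$ acting
through $\vartheta$. Since $t(\alpha)=0$, we have $\vartheta(W)=W$. So
$M_z$ is killed by $W$.

The differential of $K(\alpha)$ involves only the $\tau_k$, so it is
fixed by $\vartheta$. Hence $\F M_z=X[z]$. The algebra $R'(\alpha)$ acts
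on it through the homomorphism $R'(\alpha)\to R'(\alpha)[z]$ induced by
$\vartheta$. In particular $A[z]$ and $B[z]$ are submodules. The functor
$\F$ turns the map $M_z\to M$ into reduction modulo $z$.

Consider $\Phi=\Phi_{M_z,M}:M_z\circ M\to M\circ M_z$. It is a map
between free $\C[z]$-modules of finite rank. It is not zero, by the
formula for the composite in (D). Write $\Phi=z^a\Psi$ with $\Psi$
non-zero modulo $z$. The reduction of $\Psi$ is an endomorphism of the
simple module $M\circ M$. It is therefore a non-zero scalar.

Let $f:K_\bb\to M_z$ and $g:K_\cc\to M$ be cycles. By functoriality in
(D),
$$\Phi\,(f\circ g)=\pm(g\circ f)\,\Phi_{K_\bb,K_\cc},$$
where $\circ$ denotes the induced morphism. The class of
$\Phi_{K_\bb,K_\cc}$ lies in $R'(2\alpha)$. So, under the isomorphisms
of th.~\ref{functor} b), the map $\F\Phi$ sends $A[z]\circ B$ into
$B\circ A[z]$. The latter is a direct summand of the free
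$\C[z]$-module $X\circ X[z]$. Thus $\F\Psi$ also sends $A[z]\circ B$
into $B\circ A[z]$.

Reducing modulo $z$, we find $A\circ B\subset B\circ A$ inside
$$X\circ X=(A\circ A)\oplus(A\circ B)\oplus(B\circ A)\oplus(B\circ B).$$
Hence $A\circ B=0$ and $B=0$. So $X$ is simple. The same argument
applies to $M\circ M$, whose square is simple. It shows that
$X\circ X=\F(M\circ M)$ is simple.\qed

The first corollary proves the conjecture of [Ba], \S3.4, whenever the
representation of $GL_n(F)$ is $\square$-irreducible.

\begin{cor}\label{conj}
If $\m$ transfers and $L(\m)$ is $\square$-irreducible, then
$\LJ(L(\m))=L'(\m)$, and $L'(\m)$ is $\square$-irreducible.
\end{cor}

\pf By th.~\ref{pure}, $L'(\m)$ occurs in $\F^0L(\m)$. Apply
th.~\ref{square}.\qed

In [Ba], prop.~3.12, the conjecture is used to pass irreducibility of an
induced representation from $F$ to $D$. The functor gives the following
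with no conjecture.

\begin{cor}
Suppose that $\m_1$ and $\m_2$ transfer and that
$L(\m_1)\times L(\m_2)$ is irreducible. Then $L'(\m_1)\times L'(\m_2)$
is semisimple. It is irreducible if $L(\m_1)$ or $L(\m_2)$ is
$\square$-irreducible.
\end{cor}

\pf By th.~\ref{functor} b) and th.~\ref{pure}, it is a direct summand
of the semisimple representation $\F(L(\m_1)\times L(\m_2))$. In the
second case it has an irreducible socle, by cor.~\ref{conj} and
[KKKO].\qed

\subsection{An example}

Both parities can occur in the image of one irreducible representation.
So the hypothesis of th.~\ref{square} cannot be dropped, and $\LJ(\pi)$
need not be a representation even up to sign.

Take $d=3$, and write $[a,b]$ for the segment of characters
$\nu^a,\dots,\nu^b$. Consider the representation
$$\pi=L([0,1]+[1,5]+[2,3]+[4,6])$$
of $GL_{12}(F)$. Put $(a_i)=(0,1,2,4)$ and $(b_i)=(2,4,6,7)$. For
$\sigma\in S_4$, let
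$M_\sigma=\prod_i\delta([a_i,b_{\sigma(i)}-1])$. Here a factor is $1$ if
$b_{\sigma(i)}=a_i$, and $0$ if $b_{\sigma(i)}<a_i$. Let $w_0$ be the
longest permutation. The Kazhdan-Lusztig formula (see [LM1]) reads
$$\pi=\sum_{\sigma\ge1324}(-1)^{\ell(\sigma)-1}
P_{w_0\sigma,\,4231}(1)\,M_\sigma.$$
Only $\sigma=3214$ and $\sigma=3412$ give multisegments which transfer.
Their coefficients are $1$ and $-2$. Over $D$ we have
$\delta'([1,3])\times\delta'([4,6])=L'([1,3]+[4,6])+\delta'([1,6])$, and
$[0,5]$ lies on another line of $I'$. Hence cor.~\ref{sign} gives
$$\F^0\pi=L'([0,5]+[1,3]+[4,6]),\qquad\F^1\pi=L'([0,5]+[1,6]).$$

\section{Bibliography}

\parindent 0pt
\parskip 3pt

[Ba] A.I.~Badulescu, Correspondance de Jacquet-Langlands \'etendue \`a
toutes les repr\'esentations, arXiv preprint, January 2002.

[Ba2] A.I.~Badulescu, Global Jacquet-Langlands correspondence,
multiplicity one and classification of automorphic representations,
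{\it Invent. Math.} 172 (2008).

[BLM] A.I.~Badulescu, E.~Lapid, A.~M\'inguez, Une condition suffisante
pour l'irr\'eductibilit\'e d'une induite parabolique de $GL(m,D)$,
{\it Ann. Inst. Fourier} 63 (2013).

[BK] J.~Brundan, A.~Kleshchev, Blocks of cyclotomic Hecke algebras and
Khovanov-Lauda algebras, {\it Invent. Math.} 178 (2009).

[BKM] J.~Brundan, A.~Kleshchev, P.~McNamara, Homological properties of
finite-type Khovanov-Lauda-Rouquier algebras, {\it Duke Math. J.} 163
(2014).

[BuK] C.~Bushnell, P.~Kutzko, Semisimple types in $GL_n$,
{\it Compositio Math.} 119 (1999).

[Da1] J.-F.~Dat, Th\'eorie de Lubin-Tate non-ab\'elienne et
repr\'esentations elliptiques, {\it Invent. Math.} 169 (2007).

[Da2] J.-F.~Dat, Un cas simple de correspondance de Jacquet-Langlands
modulo $\ell$, {\it Proc. London Math. Soc.} 104 (2012).

[DKV] P.~Deligne, D.~Kazhdan, M.-F.~Vign\'eras, Repr\'esentations des
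alg\`ebres centrales simples $p$-adiques, in {\it Repr\'esentations des
groupes r\'eductifs sur un corps local}, Hermann, 1984.

[DS] M.~Duflo, V.~Serganova, On associated variety for Lie
superalgebras, arXiv:math/0509198.

[Ei] D.~Eisenbud, Homological algebra on a complete intersection, with
an application to group representations, {\it Trans. A.M.S.} 260 (1980).

[HKW] D.~Hansen, T.~Kaletha, J.~Weinstein, On the Kottwitz conjecture
for local shtuka spaces, {\it Forum Math. Pi} 10 (2022).

[HW] T.~Heidersdorf, R.~Weissauer, Cohomological tensor functors on
representations of the general linear supergroup, {\it Mem. A.M.S.} 270
(2021).

[KKK] S.-J.~Kang, M.~Kashiwara, M.~Kim, Symmetric quiver Hecke algebras
and R-matrices of quantum affine algebras, {\it Invent. Math.} 211
(2018).

[KKKO] S.-J.~Kang, M.~Kashiwara, M.~Kim, S.-j.~Oh, Simplicity of heads
and socles of tensor products, {\it Compositio Math.} 151 (2015).

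[KL] M.~Khovanov, A.~Lauda, A diagrammatic approach to categorification
of quantum groups I, {\it Represent. Theory} 13 (2009).

[KR] A.~Kleshchev, A.~Ram, Representations of Khovanov-Lauda-Rouquier
algebras and combinatorics of Lyndon words, {\it Math. Ann.} 349 (2011).

[Kn] H.~Kn\"orrer, Cohen-Macaulay modules on hypersurface singularities
I, {\it Invent. Math.} 88 (1987).

[LM1] E.~Lapid, A.~M\'inguez, Geometric conditions for
$\square$-irreducibility of certain representations of the general
linear group over a non-archimedean local field, {\it Adv. Math.} 339
(2018).

[LM2] E.~Lapid, A.~M\'inguez, Socle formulas for rigid irreducible
components of Lusztig's nilpotent varieties in type $A$,
arXiv:2610.26764.

[LV] A.~Lauda, M.~Vazirani, Crystals from categorified quantum groups,
{\it Adv. Math.} 228 (2011).

[Lu] G.~Lusztig, Canonical bases arising from quantized enveloping
algebras, {\it J. A.M.S.} 3 (1990).

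[MT] P.~McNamara, P.~Tingley, Face functors for KLR algebras,
{\it Represent. Theory} 21 (2017).

[MS] A.~M\'inguez, V.~S\'echerre, Types modulo $\ell$ pour les formes
int\'erieures de $GL_n$ sur un corps local non archim\'edien,
{\it Proc. London Math. Soc.} 109 (2014).

[Ro] R.~Rouquier, 2-Kac-Moody algebras, arXiv:0812.5023.

[SS] V.~S\'echerre, S.~Stevens, Smooth representations of $GL_m(D)$ VI:
semisimple types, {\it Int. Math. Res. Not.} (2012).

[Ta1] M.~Tadi\'c, Induced representations of $GL(n,A)$ for $p$-adic
division algebras $A$, {\it J. Reine Angew. Math.} 405 (1990).

[Ta2] M.~Tadi\'c, Representation theory of $GL(n)$ over a $p$-adic
division algebra and unitarity in the Jacquet-Langlands correspondence,
{\it Pacific J. Math.} 223 (2006).

[VV] M.~Varagnolo, E.~Vasserot, Canonical bases and KLR-algebras,
{\it J. Reine Angew. Math.} 659 (2011).

\end{document}
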